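\documentclass[12pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition*}{Definition}

\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\def\eps{\varepsilon}

\begin{document}
\title{Many-variable expanding polynomials:\\ an Elekes--R\'onyai theorem for every integer exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the obstructions to polynomial expansion with any integer exponent $d\geq 2$, over any field $\F$.
Let $f\in\F[x_1,\ldots,x_n]$ have bounded degree, with $n$ arbitrary.
We prove that either $|f(A^n)|\gg \min\{|A|^d,p\}^{1-\eps}$ for all finite $A\subset\F$, where $p$ is the characteristic (or $\infty$), or $f$ is a polynomial in boundedly many sums of terms that each involve fewer than $d$ variables.
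Neither the exponent $d$ nor the cutoff $p$ can be raised.

As an application, every polynomial distance function that depends on enough linear forms determines $|A|^{2-\eps}$ distinct distances on $A^n$, up to a constant, whenever $|A|\leq p^{1/2}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Throughout, $\F$ is a field and $p$ is its characteristic, with $p=\infty$ in characteristic zero.
The set $A\subset\F$ is finite and non-empty, and $A^n$ is its Cartesian power.
The notations $X\ll Y$, $Y\gg X$ and $X=O(Y)$ mean $X\leq CY$, and $X\approx Y$ means $X\ll Y\ll X$.
In the theorems of this section, $C$ depends only on the parameters fixed at the start of the statement, and not on $\F$, $A$ or $n$.

The expander problem asks which polynomials $f$ satisfy $|f(A^n)|\gg|A|^\alpha$ for all sets $A$ that are small compared to $p$, and how large $\alpha$ can be.
For exponents close to $1$, much is known.
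Elekes and R\'onyai \cite{ER} treated real polynomials in two variables.
Raz and Shem-Tov \cite{RS} showed that a real polynomial depending on $n\geq3$ variables has exponent $3/2$ unless it has one of the forms
\begin{equation}\label{eq:classical}
g\bigl(h_1(x_1)+\cdots+h_n(x_n)\bigr),\qquad g\bigl(h_1(x_1)\cdots h_n(x_n)\bigr).
\end{equation}
Over arbitrary fields, Pham, Vinh, and De Zeeuw \cite{PVZ} obtained the exponent $3/2$ for all non-additive quadratic polynomials that depend on three variables.
By iterating, they showed that a sum of many quadratics $g_i(x_i,y_i)$, each with a mixed term, has exponent close to $2$.

For large exponents, what is known consists mostly of examples.
Glibichuk and Konyagin \cite{GlK} proved that a signed sum of sufficiently many $d$-fold products takes $\gg\min\{|A|^d,p\}$ values in $\F_p$; see also Bourgain \cite{B}.
Garaev and Konyagin \cite{GaK} found a polynomial in $d+2$ variables with exponent $d$ over $\mathbb{C}$.
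The closest general result is that of Jahn and Raz \cite{JR} over $\R$, where the exponent increases with a certain rank of $f$ but stays below $5/2$.
On the other hand, excluding \eqref{eq:classical} does not suffice for exponent $2-\eps$.
Pohoata \cite{P} showed this for $x+y+(x-y)^2$, and Roche-Newton, Schildkraut, and Warren \cite{RSW} for $xy+z$.

We show that for each integer exponent there is a single exceptional form, the same for all degrees and all fields.
It is stated in terms of the following notion.

\begin{definition*}
The \emph{width} of a polynomial is the largest number of distinct variables that occur in one of its monomials.
\end{definition*}

Thus the polynomials of width at most one are the sums $h_1(x_1)+\cdots+h_n(x_n)$, and those of width at most two are the sums $\sum_{i,j}h_{ij}(x_i,x_j)$.

\begin{theorem}\label{thm:main}
For all integers $D,d\geq 2$ and all $\eps>0$ there is an $R$ with the following property.
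Let $f\in\F[x_1,\ldots,x_n]$ have degree at most $D$, and suppose that $f$ does not have the form
\begin{equation}\label{eq:special}
\Phi(g_1,\ldots,g_R),
\end{equation}
where $\Phi,g_1,\ldots,g_R$ are polynomials over $\F$ of degree at most $R$, and each $g_i$ has width less than $d$.
Then for every $A\subset\F$ we have
\[|f(A^n)|\gg\min\left\{|A|^d,p\right\}^{1-\eps}.\]
\end{theorem}

For $d=2$, the form \eqref{eq:special} is the additive form in \eqref{eq:classical}, with boundedly many sums in place of one.
For $d=3$, the theorem says that a polynomial without almost cubic growth must be built from boundedly many sums of pairwise interactions.
To our knowledge the theorem is new even for $\F=\R$ and $d=2$.

The polynomials \eqref{eq:special} depend on $O(n^{d-1})$ parameters, so for large $n$ the theorem applies to a general polynomial of any given degree $D\geq d$.
In particular it applies to some integer polynomials of degree $d$.
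These take $O_f(N^d)$ values on $\{1,\ldots,N\}^n$, so the exponent $d$ cannot be raised.
Taking $A=\F=\F_p$ shows that the cutoff $p$ cannot be raised either.

The theorem concerns polynomials in many variables, since every polynomial of degree at most $R$ in at most $R$ variables has the form \eqref{eq:special}.
Our proof gives no explicit value of $R$, and, unlike the three-variable bound of \cite{PVZ}, it needs all variables to range over the same set.
There are related structure theorems for polynomials over a \emph{fixed} field $\F_p$, due to Green and Tao \cite{GT}, Gowers and Karam \cite{GoK}, and Karam \cite{K}.
Their bounds depend on $p$, so they do not measure growth in terms of $|A|$.

\paragraph{Consequences.}
For $d=2$, the hypothesis can be checked by computing the rank of a coefficient matrix.

\begin{theorem}\label{thm:rank}
For all $D$ and $\eps>0$ there is an $R$ with the following property.
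Let $f(x,y)$ be a polynomial of degree at most $D$ in $x,y\in\F^n$ that is not a sum of $R$ products $\alpha(x)\beta(y)$. Then
\[|f(A^n\times A^n)|\gg\min\left\{|A|^2,p\right\}^{1-\eps}.\]
\end{theorem}

For a polynomial $\varphi$ on $\F^n$, write $\Delta_\varphi(A^n)=\{\varphi(x-y):x,y\in A^n\}$.
For $\varphi=\sum x_i^2$, the bound $|\Delta_\varphi(A^n)|\gg\min\{|A|^{2-2^{1-n}},p\}$ was proved in \cite{PVZ}, and over $\R$ the exponent $2-\eps$ follows from Guth and Katz \cite{GK}.
Le Quang-Ham \cite{Le} studied general $\varphi$ in the plane, where his bound gives exponent $4/3$ for Cartesian products.
We show that in high dimensions the exponent $2-\eps$ requires nothing special of $\varphi$.

\begin{theorem}\label{thm:distances}
For all $D$ and $\eps>0$ there is an $R$ with the following property.
If $\varphi$ has degree at most $D$ and is not a polynomial in $R$ linear forms, then
\[|\Delta_\varphi(A^n)|\gg\min\left\{|A|^2,p\right\}^{1-\eps}.\]
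\end{theorem}

The proof of Theorem \ref{thm:main} also handles several polynomials at once.

\begin{theorem}\label{thm:maps}
For all $D,d\geq2$, $s\geq1$ and $\eps>0$ there is an $R$ with the following property.
Let $u_1,\ldots,u_s$ have degree at most $D$ and width at most $d$.
Suppose that no non-trivial linear combination of them is a sum of $R$ products $gh$, where in each product $g$ and $h$ have widths at most $i$ and $d-i$ for some $1\leq i<d$. Then
\[|(u_1,\ldots,u_s)(A^n)|\gg\min\left\{|A|^d,p\right\}^{s-\eps}.\]
\end{theorem}

In Section \ref{sec:conseqs} we use this to count distinct simplices, with the optimal exponent, for any quadratic form of large rank.

\section{Many-variable expanding polynomials}\label{sec:main}

We measure a set by the degrees of the hypersurfaces that contain it, rather than by its size.
For a finite set $Y\subset\F^s$, let $\sigma(Y)$ be the least degree of a non-zero polynomial vanishing on $Y$.
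Let $H(Y,Q)$ be the dimension of the space of functions on $Y$ given by polynomials of degree at most $Q$.
Both quantities are unchanged by invertible affine maps and by field extensions.
For $Q\geq1$ and fixed $s$ and $C$ we have
\begin{equation}\label{eq:basic}
H(Y,CQ)\ll H(Y,Q),\qquad H(Y,Q)\ll\sigma(Y)Q^{s-1},\qquad |Y|\gg\sigma(Y)^s.
\end{equation}
For the first bound, cover the monomials of degree at most $CQ$ by $O(1)$ monomial multiples of those of degree at most $Q$. The other two are dimension counts.

The point of $\sigma$ is that every non-constant polynomial $\Phi$ takes at least $\sigma(Y)/\deg\Phi$ values on $Y$, since $\prod_{t\in\Phi(Y)}(\Phi-t)$ vanishes on $Y$.
We will write $f$ as a polynomial in building blocks of high rank, and show by induction on their width $e$ that their joint image has $\sigma$ close to $|A|^e$.
Lemmas \ref{lem:step} and \ref{lem:iterate} provide the gain of a factor almost $|A|$ in the inductive step.
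Lemmas \ref{lem:universal} and \ref{lem:split} put the building blocks in the form that this requires.

We use the following known facts.

\begin{theorem}\label{thm:tools}
In {\rm(c)} and {\rm(d)}, let the field be algebraically closed.
\begin{enumerate}
\item[\rm(a)] If $S\subset\F$ is finite and non-empty, then a non-zero polynomial of degree at most $Q$ in $m$ variables vanishes to order at most $Q/|S|$ at some point of $S^m$.
\item[\rm(b)] If a non-zero polynomial of degree at most $Q$ vanishes to order at least $M$ on a finite set $Z\subset\F^l$, then $\sigma(Z)\leq lQ/M$.
\item[\rm(c)] An irreducible affine variety $V$ of dimension $j$ satisfies $H(V,Q)\leq\binom{Q+j}{j}\deg V$ for all integers $Q\geq1$.
\item[\rm(d)] If an ideal $I$ is generated by polynomials of degree at most $Q$, then $\sum_V\operatorname{length}(\mathcal{O}_V/I\mathcal{O}_V)\deg V\leq Q^c$.
Here $V$ runs over the irreducible components of codimension $c$ of the zero set of $I$, and $\mathcal{O}_V$ is the local ring of the affine space along $V$.
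\end{enumerate}
\end{theorem}

Part (a) follows from the Schwartz--Zippel lemma with multiplicities \cite{DKSS}.
Part (b) follows by applying the containment $I(Z)^{(lM)}\subset I(Z)^M$ of \cite{ELS,HH} to the $l$-th power of the polynomial.
Part (c) is due to Chardin \cite{C}, and (d) is B\'ezout's inequality with multiplicities \cite[Proposition 3.3]{Ph}.
We also use that the determinant of a polynomial matrix vanishes at each point to order at least the corank at that point.

Call a polynomial map $\gamma(x;z):\F^k\times\F^l\to\F^s$ \emph{full} if it is linear in $z$, and its Jacobian with respect to $x$ has rank $s$ at some point.
In the next two lemmas all such maps have degree at most $D$ in $x$, and $0<\eps<1/10$.
Implicit constants may depend on $D$, $\eps$ and the dimensions, and $N=|A|$ is large in terms of all fixed parameters.

The first lemma says that a union of translates has a larger Hilbert function than the individual sets are assumed to have, except for few $z$.
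It rests on an idea from Lewko's proof of the Szemer\'edi--Trotter theorem over arbitrary fields \cite{L} (see also Miao and Xie \cite{MX}): the $i$-th Taylor coefficient of a polynomial along a line has degree at most $i$ in the slope.
The chain of ideals in Step 3 comes from zero estimates in transcendence theory \cite{Ph}.

\begin{lemma}\label{lem:step}
Let $\gamma$ be full, and suppose that $N^{2\eps}\leq K$, $NK\leq p$, and $N^{\eps/s}\leq Q\leq N^{1-3\eps}K$.
Let $X\subset A^k$ with $|X|\geq N^{k-\eps}$, and for each $x\in X$ let $Y_x\subset\F^s$ be finite with $H(Y_x,Q)\geq N^{-\eps}Q^s$. Put
\[Y(z)=\bigcup_{x\in X}\bigl(Y_x+\gamma(x;z)\bigr),\]
and call $z$ \emph{bad} if $H(Y(z),Q)<N^{-\eps+\eps/(2s)}Q^s$.
Then for some integer $M\geq1$ there is a non-zero polynomial of degree at most $2KM$ that vanishes to order at least $M$ at every bad $z$.
\end{lemma}

\begin{proof}
Set $m=\lceil N^{-\eps/s}Q\rceil$ and $h=\lceil N^{-\eps}Q^s/s\rceil$.

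\emph{Step 1: Reduction to one variable.}
Fix $z^0$ such that the Jacobian of $\gamma(\cdot\,;z^0)$ has rank $s$ somewhere.
Discard the $O(N^{k-1})$ points of $X$ where the rank is smaller.
For each remaining $x$, choose a basis of $\F^s$ among the vectors $\partial_b\gamma(x;z^0)$, $1\leq b\leq k$, and use the corresponding coordinates.
Consider the standard monomials of degree at most $Q$ of the ideal of $Y_x$, for a graded monomial order.
There are $H(Y_x,Q)$ of them, they are linearly independent on $Y_x$, and they are closed under taking divisors.

If one of them has all exponents at least $m$, then $m^s\geq h$ of them have all exponents less than $m$.
Otherwise each has some exponent less than $m$.
In both cases there is a coordinate in which at least $h$ of them have exponent less than $m$.
Hence there are an index $b$ and a set $Y'_x\subset Y_x$ of size $h$ with the following property.
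\begin{enumerate}
\item[$(*)$] Every function on $Y'_x$ is given by a polynomial of degree at most $Q$ that has degree less than $m$ in the direction $\partial_b\gamma(x;z^0)$.
\end{enumerate}
By pigeonholing, $\gg N^{1-\eps}$ of the points $x$ have the same $b$ and lie on one line parallel to the $b$-th axis.
We restrict $\gamma$ to this line and call the coordinate on it $\xi$.
We keep a set $B$ of these points with $|B|\approx\min\{N^{1-\eps},Q\}$, and we put
\[P=\{(\xi,y):\xi\in B,\ y\in Y'_\xi\},\qquad \Gamma(\xi)=\gamma(\xi;z^0).\]
The direction in $(*)$ is now $\Gamma'(\xi)\neq0$.

\emph{Step 2: Generic translates.}
Let $t$ be transcendental over $\F$.
We claim that if $P'\subset P$ and $|P'|\geq|P|/2$, then the set $Y^*=\{y+t\Gamma(\xi):(\xi,y)\in P'\}$ satisfies
\begin{equation}\label{eq:generic}
H(Y^*,Q)\gg N^{\eps/s}h.
\end{equation}
Write $u_1,\ldots,u_s$ for the coordinates on $\F^s$, ordered so that $\Gamma_1$ is not constant.
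For $j\geq2$, let $\psi_j(u_1,u_j)$ be the irreducible equation of the plane curve $(\Gamma_1,\Gamma_j)$.
It involves $u_j$ and has degree $O(1)<p$, so $\partial\psi_j/\partial u_j$ vanishes at $\Gamma(\xi)$ for only $O(1)$ values of $\xi$.
At all other points $\Gamma(\xi)$, the linear forms $du_1,d\psi_2,\ldots,d\psi_s$ are a basis, and all but the first vanish on $\Gamma'(\xi)$.

At least $|B|/4\gg N^{\eps/s}$ values of $\xi$ occur in at least $h/4$ points of $P'$.
Among them we choose a set $B'$ of size $\approx N^{\eps/s}$, avoiding the exceptional values, on which $\Gamma_1$ is injective.
Dilating $Y^*$ by $\tau=1/t$ gives the points $\Gamma(\xi)+\tau y$.
For $\xi\in B'$, $0\leq i<m$ and $\beta_2+\cdots+\beta_s\leq Q$, consider the polynomial
\[\left(\frac{u_1-\Gamma_1(\xi)}{\tau}\right)^{i}\ \prod_{j\geq2}\left(\frac{\psi_j}{\tau}\right)^{\beta_j}\prod_{\xi'\in B'\setminus\{\xi\}}\bigl(u_1-\Gamma_1(\xi')\bigr)^m,\]
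which has degree $O(Q)$.
Its value at $\Gamma(\xi')+\tau y$, for $\xi'\in B'$, is a polynomial in $\tau$.
At $\tau=0$ this value is zero if $\xi'\neq\xi$, and it is a fixed non-zero multiple of $y_1^i\prod_j d\psi_j(y)^{\beta_j}$ if $\xi'=\xi$.
By $(*)$, the latter functions span all functions on $Y'_\xi$.
So the evaluation matrix has rank at least $|B'|h/4$ at $\tau=0$, and hence also over $\F(\tau)$.
Now \eqref{eq:generic} follows from \eqref{eq:basic}.

\emph{Step 3: The rank of a Taylor matrix.}
Let $\Pi$ be the space of polynomials $G(\xi,y)$ of degree at most $2DQ$.
Let $J(z)$ be the matrix that sends $G\in\Pi$ to the coefficients of $T^i$, $0\leq i\leq K$, in
\[G\bigl(\xi+T,\ y+\gamma(\xi;z)-\gamma(\xi+T;z)\bigr),\qquad(\xi,y)\in P.\]
Every factor of $z$ comes with a factor of $T$, so the entries of $J(z)$ have degree at most $K$ in $z$.
In the coordinates $(\xi,u)$, where $u=y+\gamma(\xi;z)$, the matrix records Taylor coefficients in $\xi$ with $u$ fixed.
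In these coordinates the elements of $\Pi$ have degree $O(Q)<p$, and they include all $\xi^iu^\beta$ with $i,|\beta|\leq Q$.
Since $J(z)G$ depends only on the restrictions of $G$ to the lines on which $u$ is a fixed point of $Y(z)$, we have
\begin{equation}\label{eq:upper}
\operatorname{rank}J(z)\ll Q\cdot H(Y(z),Q).
\end{equation}

Now take $z=tz^0$, and work in the coordinates $(\xi,u)$ over the algebraic closure of $\F(t)$.
Write $\partial=\partial/\partial\xi$ and $\mu=\lfloor K/(s+2)\rfloor$.
For $0\leq j\leq s+2$, let $I_j$ be the ideal generated by the $\partial^iG$ with $G\in\ker J(tz^0)$ and $i\leq j\mu$.
The zero sets of these $s+3$ ideals decrease, and they all contain $P$.
At a given point of $P$, two consecutive ones must have the same local dimension.
So the point lies on a common irreducible component $V$ of the zero sets of $I_j$ and $I_{j+1}$, for some $j$.

Suppose that some $g$ in the prime ideal $I(V)$ has $\partial g\notin I(V)$.
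Let $\kappa$ be the function field of $V$.
The map $G\mapsto G(\xi+T,u)$ induces a ring homomorphism $\mathcal{O}_V\to\kappa[T]/(T^{\mu+1})$.
It kills $I_j$, because $I_{j+1}\subset I(V)$ and $\mu<p$, and it does not kill $g^\mu$.
Thus $\mathcal{O}_V/I_j\mathcal{O}_V$ has length greater than $\mu$.
By Theorem \ref{thm:tools}(d), the components of this kind with codimension $c$ have total degree $O(Q^c/K)$.
Every function on $P$ is given by a polynomial of degree $O(Q)$, so Theorem \ref{thm:tools}(c) gives $|P\cap V|\ll Q^{s+1-c}\deg V$.
The number of points of $P$ on such components is therefore
\[\ll Q^{s+1}/K\ll N^{-\eps}|P|,\]
where we used $|P|\approx\min\{N^{1-\eps},Q\}N^{-\eps}Q^s$ and the assumptions on $K$ and $Q$.

Let $P'$ consist of the other points, so that $|P'|\geq|P|/2$.
Each of them lies on a component $V$ with $\partial I(V)\subset I(V)$.
If $G$ is in the kernel, then all $\partial^iG$ vanish at such a point.
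Since $\deg G<p$, it follows that $G$ vanishes on the line through the point on which $u$ is constant.
Hence \eqref{eq:generic} gives
\[\rho:=\operatorname{rank}J(tz^0)\geq Q\cdot H(Y^*,Q)\gg N^{-\eps+\eps/s}Q^{s+1}.\]

Some $\rho\times\rho$ minor of $J(z)$ is thus a non-zero polynomial over $\F$ of degree at most $K\rho$.
At a bad $z$, the rank of $J(z)$ is at most $\rho/2$ by \eqref{eq:upper}, so this minor vanishes to order at least $M=\lceil\rho/2\rceil$.
\end{proof}

We now iterate Lemma \ref{lem:step}.
With enough maps available, we can afford to lose any fixed power of $N$ in the hypotheses.
For a finite set $Z\subset\F^{l_1}\times\cdots\times\F^{l_q}$, consider the space of polynomials of degree at most $N^\eps K$ in each of the $q$ factors.
Let $\delta(Z)$ be the dimension of its restriction to $Z$, divided by its full dimension.
Then $\delta$ is monotone and subadditive.

\begin{lemma}\label{lem:iterate}
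For all $s,d,L,\eps$ there is a $q$ with the following property.
Let $\gamma_j:\F^{k_j}\times\F^{l_j}\to\F^s$ be full for $1\leq j\leq q$, and suppose that $N^{2\eps}\leq K\leq N^d$ and $NK\leq p$.
Let $X\subset\prod_jA^{k_j}$ have density at least $N^{-L}$, and let $U:X\to\F^s$ be any function.
Let $Z\subset\prod_j\F^{l_j}$ have $\delta(Z)\geq N^{-L}$, and suppose that each coordinate $z_j\in\F^{l_j}$ takes at most $N^L$ values on $Z$.
Then for some $z\in Z$ we have
\[\sigma\Bigl(\Bigl\{U(x)+\sum_{j}\gamma_j(x_j;z_j):x\in X\Bigr\}\Bigr)\gg N^{1-4\eps}K.\]
\end{lemma}

\begin{proof}
Put $T=\lceil(2s^2(d+1)+L)/\eps\rceil+3$, and take $q>T+2(T+1)(L+1)/\eps$.
We fix the $z_j$ one at a time. After $t$ steps we have the following data:
\begin{itemize}
\item a set $S$ of $t$ indices, and a set $Z'\subset Z$ on which $z_j$ is constant for $j\in S$, with $\delta(Z')\geq N^{-(t+1)(L+1)}$;
\item a number $Q\geq N^{\eps/s}$ and a non-empty set $X'\subset\prod_{j\notin S}A^{k_j}$, such that for each $x'\in X'$ the set
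\[Y_{x'}=\Bigl\{U(x)+\sum_{j\in S}\gamma_j(x_j;z_j):x\in X\text{ extends }x'\Bigr\}\]
satisfies $H(Y_{x'},Q)\geq N^{-\eps}Q^s$.
\end{itemize}
We start with $S=\emptyset$, $Z'=Z$, $X'=X$ and $Q=N^{\eps/s}$.
We stop once $Q>N^{1-3\eps}K$.
Then any $z\in Z'$ works by \eqref{eq:basic}, since the set in the statement contains a translate of $Y_{x'}$.

Suppose that $t<T$ and that we have not stopped.
For $j\notin S$, call a value of $z_j$ \emph{heavy} if its fiber in $Z'$ has $\delta\geq N^{-(t+2)(L+1)}$.
The union of all the other fibers has $\delta\leq qN^{-1}\delta(Z')$.
So the points of $Z'$ at which all these coordinates are heavy form a set with $\delta\geq\delta(Z')/2$.
If for every $j\notin S$ the heavy values had $\sigma\leq N^{\eps/2}K$, then by \eqref{eq:basic} this set would have $\delta\ll N^{-\eps(q-t)/2}$, contrary to the choice of $q$.
We can therefore fix a $j\notin S$ whose heavy values have $\sigma>N^{\eps/2}K$.

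We will add $j$ to $S$ and replace $Z'$ by a heavy fiber.
The \emph{parent} of $x'\in X'$ is obtained by deleting its coordinate $x_j$.
Call a parent \emph{rich} if it has at least $N^{k_j-\eps}$ children in $X'$.

Suppose first that at least half of $X'$ has a rich parent.
Apply Lemma \ref{lem:step} to the children of each of the $\nu$ rich parents.
By taking powers, we may assume that all the resulting polynomials have the same $M$, so that their product has degree at most $2KM\nu$.
If every heavy value were bad for at least $\nu/2$ rich parents, then by Theorem \ref{thm:tools}(b) the heavy values would have $\sigma\leq4l_jK$, which is false.
So we can fix a heavy value that is not bad for at least $\nu/2$ rich parents.
These parents form the new $X'$, and we can multiply $Q$ by $N^{\eps/(2s^2)}$.
The density of $X'$ drops by a factor of at most $4$.

Otherwise, fix any heavy value, keep $Q$, and let the new $X'$ consist of all parents.
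This is allowed, because the set attached to a parent contains a translate of the set attached to each child.
The density of $X'$ grows by a factor of at least $N^\eps/2$.

There are at most $2s^2(d+1)/\eps+1$ steps of the first kind.
After $T$ steps, the density of $X'$ would thus be at least $4^{-T}N^{2\eps}>1$.
So the process stops earlier.
\end{proof}

For the algebraic part of the proof we pass to an ultraproduct, as Erman, Sam, and Snowden \cite{ESS} do to turn ``large rank'' into linear independence.
For the rest of this section, $d\geq2$ is fixed, $\F$ is an ultraproduct of fields, and $A\subset\F$ is an ultraproduct of finite sets.
We assume that
\[0\in A,\qquad N=|A|\text{ is infinite},\qquad N^d\leq p,\]
where $p$ is the internal characteristic.
As an ordinary field, $\F$ then has characteristic zero.
Sizes and $\sigma$ are understood internally, and Lemma \ref{lem:iterate} applies to internal sets.
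Sums, spans and generated algebras have their ordinary meaning, with finitely many terms.

Call an internal polynomial \emph{tame} if it has finite degree and takes at most $N^C$ values on $A^n$ for some finite $C$.
The number $n$ of variables may be infinite.
Tame polynomials form an $\F$-algebra.
They stay tame if we set an internal set of variables to zero, or identify variables with each other.
By interpolation, their coefficients with respect to any finite set of variables are tame.

Let $\cT_e$ be the space of tame polynomials of width at most $e$, and let $\cA_e$ be the algebra generated by $\cT_e$ and the variables.
So $\cA_0$ consists of the polynomials in finitely many variables. Put
\[\cD_1=\cT_1\cap\cA_0,\qquad \cD_e=\operatorname{span}\{gh:g\in\cT_i,\ h\in\cT_{e-i},\ 1\leq i<e\}\quad(e\geq2).\]
Then $\cT_{e-1}\subset\cD_e\subset\cT_e\cap\cA_{e-1}$.
We call a family in $\cT_e$ \emph{independent} if it is linearly independent modulo $\cD_e$.

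For a pair $\iota=(j,a)$ with $a\geq1$, write $x^\iota=x_j^a$.
We use these pairs as the basis of an internal vector space.
The \emph{support} of a vector is the set of $j$ that occur in it.
For $g\in\cT_e$, define a symmetric $e$-linear form $T_g$ as follows: $T_g(\iota_1,\ldots,\iota_e)$ is the coefficient of $x^{\iota_1}\cdots x^{\iota_e}$ in $g$ if the $e$ variables are distinct, and it is zero otherwise.

The next lemma adapts the minimal-degree argument of Bik, Draisma, and Eggermont \cite{BDE}.
As in \cite{BDLZ}, the factors that it produces are derivatives of the given polynomials, which for us ensures that they are tame.

\begin{lemma}\label{lem:universal}
Let $e\geq2$, let $u_1,\ldots,u_s\in\cT_e$ be independent, and let $r$ be finite.
To vectors $a^m_i$ $(1\leq m\leq e$, $1\leq i\leq r)$ with pairwise disjoint supports, associate the \emph{table}
\[\bigl(T_{u_k}(a^1_{i_1},\ldots,a^e_{i_e})\bigr)_{k,i_1,\ldots,i_e}\in\F^{sr^e}.\]
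Then no non-zero polynomial of finite degree vanishes on all tables.
\end{lemma}

\begin{proof}
Suppose that $\Psi$ is such a polynomial, of least degree.
One of its partial derivatives, say the one at position $(k_0,i_1,\ldots,i_e)$, is non-zero on some table.
This derivative is a non-zero polynomial of finite degree in the entries of the vectors on their given supports.
Keeping only the entries that occur in one of its monomials, we can arrange that it is non-zero for vectors supported on a finite set $J$.

Take $\iota_1,\ldots,\iota_e$ with distinct variables outside $J$, and add $\tau_m\iota_m$ to $a^m_{i_m}$ for each $m$.
The supports remain disjoint, so $\Psi$ still vanishes.
Its coefficient of $\tau_1\cdots\tau_e$ gives an identity
\begin{equation}\label{eq:relation}
\sum_kc_kT_{u_k}(\iota_1,\ldots,\iota_e)=\sum\lambda\prod_{I}t_I\bigl((\iota_m)_{m\in I}\bigr),\qquad c_{k_0}\neq0,
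\end{equation}
with constants $c_k,\lambda$ that do not depend on the $\iota_m$.
On the right there are finitely many terms.
In each of them, $I$ runs over a partition of $\{1,\ldots,e\}$ into at least two parts, and $t_I$ is some $T_{u_k}$ with vectors supported on $J$ in the slots outside $I$.

On these arguments $t_I=T_{g_I}$, where $g_I$ is a linear combination of coefficients of $u_k$, as a polynomial in the variables of $J$, at monomials with $e-|I|$ distinct variables.
In particular $g_I\in\cT_{|I|}$.
Put $u=\sum c_ku_k$, multiply \eqref{eq:relation} by $x^{\iota_1}\cdots x^{\iota_e}$, and sum over all choices of the $\iota_m$.
We find that the tame polynomial
\[e!\,u|_{x_J=0}-\sum\lambda\prod_I|I|!\,g_I\]
has width less than $e$.
So $u|_{x_J=0}\in\cD_e$.
Moreover $u-u|_{x_J=0}$ is a finite sum of terms $x_j^ag$ with $g\in\cT_{e-1}$.
Hence $u\in\cD_e$, contradicting independence.
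\end{proof}

The coefficient of a single variable may be of low rank, as it is in $\sum_ix_iy_iz_i$.
We repair this by giving many variables a common value.
It is for this step that all variables must range over the same set.

\begin{lemma}\label{lem:split}
Let $e\geq2$, let $u=(u_1,\ldots,u_s)$ be independent in $\cT_e$, and let $J$ be a finite set of variables.
After identifying some variables outside $J$ with each other, we can find an internal set $y\supset J$ of unaffected variables, disjoint finite tuples $x_1,x_2,\ldots$ of other variables, full maps $\gamma_1,\gamma_2,\ldots$, and finite tuples $z_0,z_1,z_2,\ldots$ of polynomials in $y$, such that the following hold.
\begin{enumerate}
\item[\rm(i)] The entries of all the $z_j$ together are independent in $\cT_{e-1}$, and there is one finite $L$ such that each $z_j$ takes at most $N^L$ values.
\item[\rm(ii)] If $q$ is finite and all variables other than $y$ and $x=(x_1,\ldots,x_q)$ are set to zero, then
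\[u(x,y)=u(0,y)+U(x,y)+\sum_{j=1}^q\gamma_j(x_j;z_j(y)),\]
where the coefficients of $U$, as a polynomial in $x$, have entries in $\operatorname{span}(z_0)+\cD_{e-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ bound the degrees of the $u_k$, so that only pairs $(j,a)$ with $a\leq D$ matter.
Consider the square matrix with rows indexed by $(i_1,k,i_2,\ldots,i_e)$, where $i_m\leq r$ and $k\leq s$, with columns indexed by $\ell\leq sr^e$, and with entries
\[T_{u_k}\bigl(a^1_{i_1},\ldots,a^{e-1}_{i_{e-1}},a^e_{i_e,\ell}\bigr).\]
These are distinct entries of a table.
By Lemma \ref{lem:universal}, for every finite $r$ the matrix is non-singular for some vectors with disjoint supports.
By overspill the same is true for some infinite $r$, which we fix.

The determinant has degree at most $sr^e$ in the entries of $a^1_1,\ldots,a^1_r$ on their supports.
By Theorem \ref{thm:tools}(a), we can move all these entries into $\{1,\ldots,4s\}$ so that the corank is at most $r^e/4$.
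Divide the rows into $r$ blocks according to $i_1$.
The \emph{defect} of a block is its number of rows minus its rank modulo the earlier blocks.
The defects add up to the corank, so at least $r/2$ blocks have defect at most $r^{e-1}/2$.
We keep an infinite sequence of such indices $i$ for which the support of $a^1_i$ misses $J$.
Let $y$ consist of $J$ and of all variables outside the supports of $a_1^1,\ldots,a^1_r$.

In the support of each kept $a^1_i$, identify variables $j$ and $j'$ whenever $a^1_i(j,a)=a^1_i(j',a)$ for all $a$.
This leaves a tuple $x_i$ of at most $(4s)^D$ variables.
For $\xi\in x_i$ and $1\leq a\leq D$, let $[\xi^a]u$ be the coefficient of $\xi^a$ in $u$, after all variables except $\xi$ and $y$ have been set to zero.
Its entries lie in $\cT_{e-1}$. Put
\[u^{(i)}=\sum_{\xi\in x_i}\sum_aa^1_i(\xi,a)\,[\xi^a]u.\]
A monomial of $u_k$ with $e-1$ variables from $y$ has at most one other variable.
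So the $(e-1)$-linear form of $u^{(i)}_k$ is the restriction of $T_{u_k}(a^1_i,\cdot,\ldots,\cdot)$ to vectors supported on $y$.

We claim that the $u_k^{(i)}$ are independent.
Suppose that a non-trivial combination $g$ of them lies in $\cD_{e-1}$.
The corresponding combinations of rows form the matrix with $r^{e-1}$ rows and entries $T_g(a^2_{i_2},\ldots,a^e_{i_e,\ell})$.
This matrix has rank $O(r^{e-2})$.
Indeed, if $e=2$, then $g$ involves finitely many variables, so only finitely many entries are non-zero.
If $e\geq3$, then on vectors with disjoint supports $T_g$ is a finite sum of products of two forms, in complementary non-empty sets of slots.
In each product, the factor involving $\ell$ depends on at most $e-2$ row indices, so the product has rank at most $r^{e-2}$.
It follows that the last block occurring in $g$ has defect at least $r^{e-1}-O(r^{e-2})$.
This contradiction proves the claim.

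Let $E_i\subset\cT_{e-1}/\cD_{e-1}$ be spanned by the entries of the $[\xi^a]u$ with $\xi\in x_i$.
These spaces have bounded dimension.
Choose a finite-dimensional space $E$ and an infinite set of indices on which $\dim\,(E_i+E)/E$ is constant and as small as possible.
By minimality, enlarging $E$ by finitely many vectors lowers this dimension for only finitely many of these indices.
So we can greedily choose an infinite subsequence for which the sum of the spaces $(E_i+E)/E$ is direct.
By the claim, the entries of $u^{(i)}$ are linearly dependent modulo $E$ for at most $\dim E$ indices, and we discard those.

Let $z_0$ represent a basis of $E$.
Among the entries of the $[\xi^a]u$, choose a basis $z_i$ of $(E_i+E)/E$.
Each such entry is a fixed linear combination of $D+1$ values of some $u_k$, so (i) holds.
There are constant matrices $\Lambda_{\xi,a}$ with $[\xi^a]u\equiv\Lambda_{\xi,a}z_i$ modulo $\operatorname{span}(z_0)+\cD_{e-1}$.
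Set $\gamma_i(x_i;z)=\sum_{\xi,a}\xi^a\Lambda_{\xi,a}z$.
A monomial in two or more variables of $x$ has a coefficient of width at most $e-2$, so (ii) holds too.

It remains to make the maps full.
For every non-zero $c\in\F^s$, the class of $c\cdot u^{(i)}$ is not in $E$, so $c\cdot\gamma_i$ has a non-zero partial derivative in one of the variables of $x_i$.
Given $s$ of the maps, we can therefore choose from each in turn a value of a partial derivative that lies outside the span of those chosen before.
So the sum of any $s$ of the maps is full.
We finish by merging the tuples $x_i$ and $z_i$, for $i\geq1$, in groups of $s$.
\end{proof}

We can now carry out the induction on the width.

\begin{lemma}\label{lem:spread}
Let $e\geq1$, let $u=(u_1,\ldots,u_s)$ be independent in $\cT_e$, and let $\eta>0$ be real.
Let $v$ be a finite tuple in $\cA_{e-1}$, and let $h\in\cA_{e-1}$ be non-zero.
Then there is an internal set $Y\subset A^n$ on which $v$ is constant and $h$ does not vanish, such that
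\[\sigma(u(Y))\geq N^{\min\{e,d\}-\eta}.\]
\end{lemma}

\begin{proof}
Let $e=1$.
Then $v$ and $h$ involve finitely many variables, which we fix in $A$ so that $h\neq0$.
Each $u_k$ is a sum of one-variable polynomials, and every non-trivial combination of the $u_k$ involves infinitely many variables.
So, as at the end of the previous proof, we can choose $s$ further variables in which $u$ has non-zero Jacobian determinant.
Let these range over $A$, and set the rest to zero.
If $\Psi\neq0$ vanishes on the image, then $\Psi\circ u$ is a non-zero polynomial that vanishes on $A^s$, and hence $\deg\Psi\gg N$.

Let $e\geq2$.
We may assume that the entries of $v$ lie in $\cT_{e-1}$, and that $h$ is a polynomial in $v$.
Apply Lemma \ref{lem:split}, with $J$ the set of variables of some monomial of $h$.
Increase $L$ so that $v$ takes at most $N^L$ values. Put
\[\eps=\min\{\eta,1\}/20,\qquad K=N^{\min\{e,d\}-1-3\eps},\]
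and take $q$ from Lemma \ref{lem:iterate}.
Note that $L$ was fixed before $q$.
Set all variables except $y$ and $x=(x_1,\ldots,x_q)$ to zero.

Extend $(z_0,\ldots,z_q)$ to a finite independent tuple $z$ that spans the entries of $v(0,y)$ modulo $\cD_{e-1}$.
The coefficients of $v(x,y)-v(0,y)$, as a polynomial in $x$, have width at most $e-2$.
Hence there is a finite tuple $w(y)$ in $\cA_{e-2}$, and there are polynomials $\widehat U,\widehat v,\widehat h$, with
\[U(x,y)=\widehat U(x,z_0,w),\qquad v(x,y)=v(0,y)+\widehat v(x,w),\qquad h(x,y)=\widehat h(x,z,w).\]
By the choice of $J$ we have $h(x,y)\neq0$.
So some coefficient of $\widehat h$, as a polynomial in $(x,z)$, becomes a non-zero element $h'\in\cA_{e-2}$ when we substitute $w(y)$.
By induction, applied to $z,w,h'$, there is a set $Y'$ of values of $y$ on which $w$ equals a constant $w^*$ and $h'\neq0$, and which satisfies
\[\sigma(z(Y'))\geq N^{2\eps}K.\]
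In particular $\widehat h(x,z,w^*)$ is a non-zero polynomial in $(x,z)$.

The map $x\mapsto\widehat v(x,w^*)$ takes at most $N^L$ values as the variables of $x$ range over $A$.
So its fibers of density at least $N^{-L}/2$ cover at least half of this grid.
By the Schwartz--Zippel lemma, one such fiber $X$ contains a point $x^*$ for which $\widehat h(x^*,z,w^*)$ is a non-zero polynomial in $z$.
Remove from $Y'$ the points where this polynomial vanishes.
This lowers $\sigma(z(Y'))$ by $O(1)$, so it still exceeds $qN^\eps K$.
The image of $Y'$ under $(z_1,\ldots,z_q)$ therefore has $\delta=1$.
By subadditivity, there is a subset $Y''\subset Y'$ on which $z_0$ is constant, and whose image $Z$ has $\delta(Z)\geq N^{-L}$.

For $y\in Y''$, the function $U(x,y)$ does not depend on $y$.
We may assume that $q$ was chosen for $L+1$ in place of $L$, so that Lemma \ref{lem:iterate} applies to $X$ and $Z$.
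Since $u(0,y)$ is only a translation, we obtain a $y\in Y''$ such that $Y=X\times\{y\}$ satisfies
\[\sigma(u(Y))\gg N^{1-4\eps}K=N^{\min\{e,d\}-7\eps}.\]
On $Y$ the tuple $v$ is constant.
Hence so is $h$, and its value is $h(x^*,y)\neq0$.
Undoing the identification of variables, we regard $Y$ as a subset of $A^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem fails for some $D$, $d$ and $\eps<1$.
Then for every $R$ there are a field, a polynomial not of the form \eqref{eq:special}, and a set $A$, such that $|f(A^n)|<R^{-1}\min\{|A|^d,p\}^{1-\eps}$.
Replace $A$ by a subset of size $N=\min\{|A|,\lfloor p^{1/d}\rfloor\}$. Then
\begin{equation}\label{eq:small}
1\leq|f(A^n)|<R^{-1}(2N)^{d(1-\eps)},
\end{equation}
so $N\to\infty$ as $R\to\infty$.
Translating the variables preserves degree and width, so we may assume that $0\in A$.

Take a non-principal ultraproduct of these examples.
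The resulting polynomial $f$ is tame by \eqref{eq:small}, so $f\in\cA_D$.
By \L o\'s's theorem $f\notin\cA_{d-1}$, since otherwise almost all of the examples would have the form \eqref{eq:special}.
Let $e\geq d$ be least with $f\in\cA_e$.

Write $f$ as a polynomial in finitely many elements of $\cT_e$, and let $u$ be a basis of their span modulo $\cD_e$.
Since $\cD_e\subset\cA_{e-1}$, we get a finite expansion
\[f=\sum_\beta v_\beta u^\beta,\qquad v_\beta\in\cA_{e-1}.\]
By the minimality of $e$, some $v_\beta$ with $\beta\neq0$ is non-zero; call it $h$.
Apply Lemma \ref{lem:spread} to $u$, $v=(v_\beta)$ and $h$, with $\eta=\eps$.
On the resulting set $Y$ we have $f=\Phi(u)$ for a non-constant polynomial $\Phi$ of finite degree. Therefore
\[|f(A^n)|\geq\sigma(u(Y))/\deg\Phi\gg N^{d-\eps},\]
which contradicts \eqref{eq:small}.
\end{proof}

\section{Consequences of Theorem \ref{thm:main}}\label{sec:conseqs}

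\begin{proof}[Proof of Theorem \ref{thm:rank}]
A polynomial of width at most one in $(x,y)$ has the form $g'(x)+g''(y)$.
Expanding $\Phi$, we see that a polynomial of the form \eqref{eq:special} with $d=2$ is a sum of boundedly many products $\alpha(x)\beta(y)$.
If $R$ exceeds this bound, then Theorem \ref{thm:main} applies to $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:distances}]
The bound is trivial for $p\leq D$, so let $p>D$.
Take $R$ from Theorem \ref{thm:rank}.
We are done unless
\[\varphi(x-y)=\sum_{i=1}^R\alpha_i(x)\beta_i(y).\]
In that case, comparing the terms that are linear in $y$ shows that all first-order partial derivatives of $\varphi$ lie in the span of the $\alpha_i$.
So the directions $a$ with $\partial_a\varphi=0$ form a subspace of codimension at most $R$.
Since $p>D$, the polynomial $\varphi$ is constant along this subspace.
It is therefore a polynomial in $R$ linear forms, contrary to assumption.
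\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
We may assume $\eps<1$.
Take an ultraproduct of counterexamples, as in the proof of Theorem \ref{thm:main}.
It has $|u(A^n)|\ll N^{d(s-\eps)}$, so the $u_k$ are tame, and by hypothesis they are independent in $\cT_d$.
Lemma \ref{lem:spread} with $\eta=\eps/s$, together with \eqref{eq:basic}, gives $|u(A^n)|\gg N^{ds-\eps}$.
This is a contradiction.
\end{proof}

We end with the application to simplices.

\begin{theorem}
For all $k\geq2$ and $\eps>0$ there is an $R$ with the following property.
If $p\neq2$ and $\varphi$ is a quadratic form on $\F^n$ of rank greater than $2R$, then the number of distinct tuples $(\varphi(x_i-x_j))_{i<j}$ with $x_1,\ldots,x_k\in A^n$ is
\[\gg\min\left\{|A|^2,p\right\}^{\binom k2-\eps}.\]
\end{theorem}

\begin{proof}
Consider a linear combination of the polynomials $\varphi(x_i-x_j)$ in which the pair $(i,j)$ occurs.
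Its terms that are bilinear in $x_i$ and $x_j$ have a coefficient matrix of rank greater than $2R$.
In a sum of $R$ products of two polynomials of width at most one, that matrix has rank at most $2R$.
So Theorem \ref{thm:maps} applies with $d=2$ and $s=\binom k2$.
\end{proof}

Integer forms and $A=\{1,\ldots,N\}$ show that the exponent $\binom k2$ cannot be raised.

\end{document}
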